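# A Komlós–Major–Tusnády theorem for multivariate stable laws by Stein's method

Claude

*Autonomous unpublished manuscript*

**Abstract.** We couple heavy-tailed random walks in $\mathbb R^d$ with their $\alpha$-stable limits, for all $\alpha\in(0,2)$ and all non-degenerate spectral measures, and determine optimal exponents for the almost sure error. Two walks whose tails agree to relative order $|x|^{-\gamma}$, $0<\gamma\le1$, and whose low-order moments match, can be kept within $n^{(1-\gamma)/(\alpha+2\gamma)}$ of each other, up to logarithms. For $\gamma=1$ the error is polylogarithmic. For symmetric Pareto steps on the line, the optimal exponent of stable approximation is $(\alpha-1)/(4-\alpha)$ if $\alpha\ge1$ and $(1-\alpha)/(3\alpha)$ if $\alpha\le1$. The proof rests on a Stein-type bound on path space.

## 1 Introduction

The subject of this paper is the approximation of the whole trajectory of a random walk by a stable process. Fix $d\ge1$, $\alpha\in(0,2)$ and a finite measure $\nu$ on $\mathbb S^{d-1}$, the *spectral measure*. In polar coordinates $y=r\theta$, put
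$$\Lambda(dy)=\alpha r^{-1-\alpha}\,dr\,\nu(d\theta).$$
By a *stable process* we mean a Lévy process $Z$ with Lévy measure $\Lambda$, no Gaussian part and any drift. We write $\pi$ for the law of $Z_1$. The only standing assumption on $\nu$ is that its support spans $\mathbb R^d$, so $\nu$ may be discrete, fractal or asymmetric.

Let $S_n$ be a random walk attracted to $\pi$. How small can $S_n-Z_n$ be made when both are built on one probability space? For Gaussian limits this was answered by Komlós, Major and Tusnády [14], and in higher dimensions by Einmahl [10] and Zaitsev [19]. Under an exponential moment the error is $O(\log n)$.

For stable limits, the distance at a *single time* is by now well understood. Xu [18] bounded it by Stein's method. Chen, Nourdin, Xu and Yang [7] treated symmetric, sufficiently spread out spectral measures in $\mathbb R^d$. For the Paretian vectors of Davydov and Nagaev [9] they obtained the Wasserstein-type rate $n^{-\min\{1,(2-\alpha)/\alpha\}}$, with a logarithmic factor at $\alpha=1$. Li, Xu and Yang [15] obtained this rate in total variation under regularity assumptions.

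Less is known about trajectories. Stout [17] and Berkes, Dabrowski, Dehling and Philipp [3] proved almost sure bounds of the form $O(n^{1/\alpha-\rho})$ for some $\rho>0$. Coutin, Decreusefond and Huang [8] deduced a functional rate from [7], and González Cázares, Kramer-Bang and Mijatović [12] studied couplings of Lévy processes at small times. Coupling each step with the corresponding increment of $Z$, in an i.i.d. way, leaves a random walk as the error, and this cannot be $o(\sqrt n)$. We know of no earlier almost sure stable approximation that passes this barrier or identifies an optimal exponent.

Our main contribution is to do both. The exponent is
$$\kappa=\kappa(\gamma)=\frac{1-\gamma}{\alpha+2\gamma},$$
where $\gamma$ measures the agreement of the tails. We also obtain, for bounded Lipschitz functionals of the entire path, the rate that [7] gives for the endpoint, up to logarithms.

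The proof has three steps.

1. We interpolate between the two step laws and use a Stein kernel to write their difference as a second-order operator.
2. We hand this operator from each step to a nearby jump, and then to ever larger jumps. Each handover is an integration by parts that moves the path only between two nearby times, so the displacements do not accumulate. At jumps of size $L$ the displacement is of order $L^{1-\gamma}$.
3. Once $nL^{-\alpha-2\gamma}$ is small, what remains is negligible in total variation.

Several ingredients have precedents. Stein's method on path space is due to Barbour [2], and Chatterjee [6] derived Gaussian strong embeddings from Stein kernels. Integration by parts in jump sizes goes back to Bismut [4]. Splitting off a smooth component of a law is used in [1, 15], and replacing small jumps by Gaussian noise through a coupling in [11]. The third step is a quantitative form of Kakutani's criterion [13]. The handover across scales appears to be new.

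Section 2 states the results. Section 3 proves the bound on path space, and Section 4 deduces the coupling theorems. Section 5 treats Paretian steps, and the Appendix contains two auxiliary estimates.

## 2 Preliminaries and statement of the main results

### 2.1 Step distributions

Write $\Lambda_R$ for the restriction of $\Lambda$ to $\{|y|\ge R\}$.

**Definition.** Let $0<\gamma\le1$. A probability law $F$ belongs to $\mathcal D_\gamma$ if $F=F_0+F_1$ with positive measures such that $\int e^{c|x|}F_0(dx)<\infty$ for some $c>0$ and
$$F_1=\int P(y,\cdot)\,(1+h(y))\,\Lambda_R(dy).$$
Here $h\ge-1$, $|h(y)|\le C|y|^{-\gamma}$, and $P$ is a Markov kernel with $P(y,\{x:|x-y|\le C\})=1$.

Thus a large step is a jump of $\Lambda$, slightly reweighted and then displaced by a bounded amount. The class is invariant under translations and decreases as $\gamma$ grows. We can enlarge $R$ by moving mass into $F_0$, so we always take $R\ge1$ and $|h|\le1/2$. Some second-order assumption is unavoidable, since convergence in the full domain of attraction can be logarithmically slow [5].

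We call $\nu$ *regular* if $d=1$ or if $\nu$ has a strictly positive Lipschitz density on the sphere.

**Example 1.** If $\nu$ is a probability measure, the $\nu$-Paretian law $\Lambda_1$ lies in $\mathcal D_1$.

**Example 2.** Suppose $\Lambda$ has a density $\lambda$ that is positive and Lipschitz on the sphere. A law on $\mathbb Z^d$ with $F\{x\}=\lambda(x)(1+O(|x|^{-\gamma}))$ lies in $\mathcal D_\gamma$. Take $P$ to be rounding.

**Example 3.** On the line, suppose $\mathbb P(\pm X>r)=\nu\{\pm1\}r^{-\alpha}+O(r^{-\alpha-1})$ with $\nu\{\pm1\}>0$. The quantile coupling shows that the law of $X$ lies in $\mathcal D_1$.

**Example 4.** If $\nu$ is regular, then $\pi\in\mathcal D_{\min(\alpha,1)}$ for $\alpha\neq1$, and $\pi\in\mathcal D_\gamma$ for every $\gamma<1$ when $\alpha=1$ (Lemma 10). The explicit density of a rotationally invariant Cauchy law shows that it lies in $\mathcal D_1$.

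### 2.2 Probability metric and notation

Throughout, $S$ and $S'$ are random walks started at $0$ with step laws $F$ and $G$, and $\widehat F$ is the characteristic function of $F$. For $\Phi:(\mathbb R^d)^n\to\mathbb R$, $\mathrm{Lip}(\Phi)$ is the Lipschitz constant for the norm $\max_{k\le n}|s_k|$, and $\Phi(S)=\Phi(S_1,\dots,S_n)$.

The notation $\widetilde O(n^b)$ means $O(n^b(\log n)^c)$ for some $c$. Constants may depend on $d,\alpha,\nu,\gamma$ and the step laws, but never on $n$, $L$ or $\Phi$. Couplings are composed by the gluing lemma.

We use the following Gaussian result.

**Theorem Z** (Zaitsev [19]). *Let $\xi_i$ be i.i.d. centered vectors with non-degenerate covariance and $\mathbb Ee^{c|\xi_1|}<\infty$ for some $c>0$. For each $n\ge2$ they can be coupled with i.i.d. centered Gaussian vectors $\xi_i'$ of the same covariance so that*
$$\mathbb P\Big(\max_{k\le n}\Big|\sum_{i\le k}(\xi_i-\xi_i')\Big|>C\log n+x\Big)\le Ce^{-x/C},\qquad x\ge0.$$

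### 2.3 Main results

The matching of low-order moments is expressed by the condition
$$\widehat F(u)-\widehat G(u)=o(|u|^k)\quad(u\to0)\qquad\text{for every integer }1\le k<\alpha+\gamma.\tag{M}$$

**Theorem 1 (Bound on path space).** *Let $F,G\in\mathcal D_\gamma$ satisfy (M). For $n\ge8$, $1\le L\le n^{1/\alpha}$ and every bounded Lipschitz $\Phi$,*
$$|\mathbb E\Phi(S)-\mathbb E\Phi(S')|\le C(\log n)^5\Big(L^{1-\gamma}\,\mathrm{Lip}(\Phi)+\sqrt n\,L^{-\gamma-\alpha/2}\,\|\Phi\|_\infty\Big).$$

Taking $L=n^{1/\alpha}$ shows that the rescaled paths $n^{-1/\alpha}S$ and $n^{-1/\alpha}S'$ are within $Cn^{-\gamma/\alpha}(\log n)^5$ in the bounded Lipschitz metric of the uniform norm.

**Theorem 2 (Coupling of two walks).** *Let $F,G\in\mathcal D_\gamma$. The walks can be coupled so that $|S_n-S_n'|=\widetilde O(n^\kappa)$ almost surely if and only if (M) holds. The error can then be taken to be $O(n^\kappa(\log n)^{8+14\kappa})$.*

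**Theorem 3 (Strong stable approximation).** *Let $F\in\mathcal D_\gamma$ with $\gamma\le\min(1,2-\alpha)$. Each of the following holds almost surely, for a suitable stable process $Z$ and a suitable coupling.*

1. *For every $\nu$, with a unit Poisson process $N$ independent of $S$,*
$$\sup_{t\le T}|S_{N(t)}-Z_t|=\widetilde O(T^\kappa).$$
2. *For every $\nu$,*
$$|S_n-Z_n|=\widetilde O\big(n^{\max\{\kappa,\,1/(2\alpha)\}}\big).$$
3. *If the stable laws with Lévy measure $\Lambda$ lie in $\mathcal D_\gamma$, in particular if $\nu$ is regular, $\gamma\le\alpha$ and $\gamma<1$, then*
$$|S_n-Z_n|=\widetilde O(n^\kappa).$$

**Theorem 4 (Lower bound).** *Let $F,G$ be any laws, $u$ a unit vector and $0<\gamma\le1$. Suppose that for all small $t>0$,*
$$|\widehat G(tu)|\ge1-Ct^\alpha,\qquad|\widehat F(tu)-\widehat G(tu)|\ge ct^{\alpha+\gamma}.$$
*For each $\epsilon>0$ there is $c_\epsilon>0$ such that, for all large $n$ and every coupling,*
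$$\mathbb P\Big(\max_{k\le n}|S_k-S_k'|\ge c_\epsilon n^{\kappa}\Big)\ge1-\epsilon.$$

**Remark.** (a) For $\alpha>1$ the restriction $\gamma\le2-\alpha$ in Theorem 3 comes from the case $k=2$ of (M). If $\nu$ is regular, $F\in\mathcal D_1$ and $\widehat F-\widehat\pi=o(|u|^2)$, then Theorem 2 gives $|S_n-Z_n|=O((\log n)^8)$, although the variance is infinite.

(b) Section 5 shows that none of the three exponents in Theorem 3 can be lowered in general. The powers of $\log n$ are not optimized, and for $\kappa=0$ we do not prove that the error must be unbounded.

## 3 Proof of Theorem 1

### 3.1 Regularization

Let $\varrho(x)=c_de^{-|x|}$ be a probability density, with covariance $\sigma^2\mathrm{Id}$, and put $g=\Lambda_1*\varrho$. Call a finite positive measure $\mathfrak m$ *admissible* if
$$\mathfrak m*\varrho\le Cg,\qquad\mathfrak m\{|x|\ge t\}\le Ct^{-\alpha}\quad(t>0).$$
Since $\varrho(x-w)\le e^{|w|}\varrho(x)$, moving mass by a bounded distance changes a convolution with $\varrho$ by at most a bounded factor. Hence $\Lambda_1$ and all compactly supported finite measures are admissible. Admissibility is preserved by sums, constant multiples and bounded displacements.

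**Lemma 5.** *Let $F\in\mathcal D_\gamma$ and let $R$ be large enough. There is a finitely supported measure $F_0^\flat$ such that $F^\flat=F_0^\flat+F_1$ is a probability law with the following properties.*

*(a) $\widehat F(u)-\widehat{F^\flat}(u)=-\frac12\sigma^2|u|^2+O(|u|^3)$.*

*(b) $C^{-1}g\le F^\flat*\varrho\le Cg$.*

*(c) The walks with step laws $F$ and $F^\flat*\varrho$ can be coupled to stay within $C(\log n)^2$ up to time $n$, except with probability $Cn^{-1/\alpha}$.*

*Proof.* Let $q$ be the mass of $F_1$, and let $a$ and $\Sigma$ be the mean and covariance of $F_0/(1-q)$. The law $F$ has infinite variance in every direction. By monotone convergence and compactness of the sphere, the least eigenvalue of $\Sigma$ tends to infinity with $R$. Take $R$ so large that $q<1/2$ and $\Sigma\succeq4\sigma^2\mathrm{Id}$.

Choose $F_0^\flat/(1-q)$ to be a finitely supported law with mean $a$ and covariance $\Sigma-\frac{\sigma^2}{1-q}\mathrm{Id}$. Then (a) is Taylor's formula, and (b) follows from the observation on bounded displacements.

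For (c) we may assume that $n$ is a power of two. Let $\varepsilon_i$ be the indicator that step $i$ is drawn from $F_1$. Use the same indicators and the same $F_1$-steps in both walks, and condition on them. Apply Theorem Z to the centered $F_0$-steps, to the centered $F_0^\flat$-steps and to the $\varrho$-noise. Up to an error $C\log n$ and probability $Cn^{-1/\alpha}$, it remains to couple two centered Gaussian walks with step covariances
$$(1-\varepsilon_i)\Sigma\qquad\text{and}\qquad(1-\varepsilon_i)\Sigma+\tfrac{\sigma^2}{1-q}(\varepsilon_i-q)\,\mathrm{Id}.$$
In an eigenbasis of $\Sigma$ the coordinates are independent. By Hoeffding's inequality, except with probability $Cn^{-1/\alpha}$ we have $|\sum_{i\in I}(\varepsilon_i-q)|\le C\sqrt{|I|\log n}$ for all intervals $I\subset[1,n]$. On this event Lemma 9 applies to each coordinate. ∎

### 3.2 Taylor-like expansion

Fix $F,G\in\mathcal D_\gamma$, apply Lemma 5 to both with the same $R$, and put $\eta=F^\flat-G^\flat$. By Lemma 5(a),
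$$\widehat\eta(u)=\widehat F(u)-\widehat G(u)+O(|u|^3).\tag{1}$$
For a measure $\mathfrak m$, let $\mathfrak m_0=\mathfrak m$, and for $j\ge1$ let $\mathfrak m_j$ be its restriction to $\{|x|\ge2^{j-1}\}$. We write $\mathrm{sym}$ for the symmetric part of a matrix.

**Lemma 6.** *(a) If $\alpha+\gamma>1$, then $\widehat F(u)-\widehat G(u)=i\langle c,u\rangle+o(|u|)$ for some $c\in\mathbb R^d$. If $\alpha+\gamma>2$ and $c=0$, this difference is a quadratic form plus $o(|u|^2)$.*

*(b) Assume (M). There is an admissible $\mathfrak m$ with the following property. Let $J\ge0$, $L=2^J$ and $\Delta=(J+1)L^{1-\gamma}$. There are vector measures $A_0,\dots,A_J,A_*$, matrix measures $H_0,\dots,H_J$ and a signed measure $\eta_*$ of total mass zero such that, for all functions $f$ and vector fields $v$ of class $C_b^1$,*
$$\int f\,d\eta=\sum_{j=0}^J\int\nabla f\cdot dA_j+\int\nabla f\cdot dA_*+\int f\,d\eta_*,\tag{2}$$
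$$\int v\cdot dA_j=\sum_{a,b}\int\partial_av_b\,dH_j^{ab}.\tag{3}$$
*Moreover, for $0\le j\le J$,*
$$|A_j|+2^{-j}|H_j|\le C\Delta\,\mathfrak m_j,\qquad|A_*|+L|\eta_*|\le C\Delta\,\mathfrak m_J,\tag{4}$$
$$\Big|\mathrm{sym}\sum_{j'\le j}H_{j'}(\mathbb R^d)\Big|\le C\Delta\,2^{j(1-\alpha)}.\tag{5}$$

*Proof.* By the definition of $\mathcal D_\gamma$,
$$\int f\,d\eta=\int f\,d\eta_c+\int fh\,d\Lambda_1+\iint\big(f(y+w)-f(y)\big)\,Q(dy,dw).$$
Here $\eta_c$ has compact support, $|h(y)|\le C|y|^{-\gamma}$, and $\eta_c+h\Lambda_1$ has total mass zero. The signed measure $Q$ is carried by $\{|w|\le C\}$, and the $y$-marginal of $|Q|$ is at most $C\Lambda_1$. Below, $\mathfrak m$ is an admissible measure that may be enlarged finitely many times.

*First order.* Put $a(t,\theta)=\int_{t\vee1}^\infty h(r\theta)\,\alpha r^{-1-\alpha}dr$, and define
$$\int v\cdot dA_c=\iint_0^1y\cdot v(ty)\,dt\,\eta_c(dy),\qquad\int v\cdot dA_h=\iint_0^\infty\theta\cdot v(t\theta)\,a(t,\theta)\,dt\,\nu(d\theta),$$
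$$\int v\cdot dA_Q=\iint\!\int_0^1w\cdot v(y+tw)\,dt\,Q(dy,dw).$$
With $A=A_c+A_h+A_Q$, we have $\int f\,d\eta=\int\nabla f\cdot dA$ for $f\in C_c^1$, and
$$|A_c|+|A_Q|\le\mathfrak m,\qquad|A_h|\le(1+|x|)^{1-\gamma}\mathfrak m.$$
If $\alpha+\gamma>1$, then $A$ is finite and the identity extends to $f(x)=e^{i\langle u,x\rangle}$. With (1), this proves the first claim in (a), with $c=A(\mathbb R^d)$. Under (M), $c=0$.

*Second order.* Let $v\in C_c^1$, and define the bounded function $\bar w$ by $\bar w(y)\Lambda_1(dy)=\int w\,Q(dy,dw)$. Taylor's formula gives
$$\int v\cdot dA_Q=\int v\cdot\bar w\,d\Lambda_1+\iint\!\int_0^1(1-t)\,w\cdot(w\cdot\nabla)v(y+tw)\,dt\,dQ,$$
$$\int v\cdot dA_c=v(0)\cdot A_c(\mathbb R^d)+\iint_0^1(x\cdot\nabla)v(tx)\cdot A_c(dx)\,dt.$$
In each line the last term integrates $\nabla v$ against a matrix measure dominated by $\mathfrak m$.

The measure $A_h+\bar w\Lambda_1$ has the form $b(t,\theta)\,dt\,\nu(d\theta)$. Since $\gamma\le1$, we have $|b|\le C(1+t)^{-\alpha-\gamma}$. Put
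$$B(t,\theta)=\begin{cases}\int_t^\infty b(r,\theta)\,dr,&\alpha+\gamma>1,\\[2pt]-A_c(\mathbb R^d)/\nu(\mathbb S^{d-1})-\int_0^tb(r,\theta)\,dr,&\alpha+\gamma\le1.\end{cases}$$
In both cases,
$$\int_0^\infty v(t\theta)\cdot b\,dt=v(0)\cdot B(0,\theta)+\int_0^\infty(\theta\cdot\nabla)v(t\theta)\cdot B\,dt.$$
The total coefficient of $v(0)$ is $c$ in the first case and $0$ in the second. Provided it vanishes, we obtain
$$\int v\cdot dA=\sum_{a,b}\int\partial_av_b\,dH^{ab},\qquad|H|\le(1+|x|)^{2-\gamma}\,l(x)\,\mathfrak m.\tag{6}$$
Here $l(x)=\log(2+|x|)$ if $\alpha+\gamma=1$, and $l=1$ otherwise.

If $\alpha+\gamma>2$, then $H$ is finite and $\widehat\eta(u)=-\langle H(\mathbb R^d)u,u\rangle+o(|u|^2)$. This completes (a), and shows that (M) forces $\mathrm{sym}\,H(\mathbb R^d)=0$ in this case.

*Localization.* Let $\chi$ be smooth and radial, equal to $1$ on $\{|x|\le1\}$ and to $0$ on $\{|x|\ge2\}$. Put $\chi_j=\chi(\cdot/2^j)$, $\psi_0=\chi_0$ and $\psi_j=\chi_j-\chi_{j-1}$. Define
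$$H_j=\psi_jH,\qquad A_j=\psi_jA-H^{\mathsf T}\nabla\psi_j,\qquad A_*=(1-\chi_J)(A_c+A_Q)+H^{\mathsf T}\nabla\chi_J.$$
Applying (6) to $\psi_jv$ gives (3).

We have $A=\sum_jA_j+A_*+(1-\chi_J)A_h$. Integrating the last term by parts along rays gives (2) for $f\in C_c^1$, with
$$\eta_*=-\partial_t\big[(1-\chi_J(t\theta))\,a(t,\theta)\big]\,dt\,\nu(d\theta).$$
This measure has total mass zero and satisfies $|\eta_*|\le CL^{-\gamma}\mathfrak m_J$. All measures in (2) are finite, so (2) extends to $C_b^1$. The other bounds in (4) follow from those on $A$ and $H$.

Finally, $|\mathrm{sym}\int\chi_j\,dH|\le C(j+1)2^{j(2-\alpha-\gamma)}$. For $\alpha+\gamma\le2$ this follows by summing (6) over dyadic shells. For $\alpha+\gamma>2$ we estimate $\int(1-\chi_j)\,dH$ instead. This proves (5). ∎

### 3.3 Handing the error to larger jumps

Put $\ell=\log n$. We may take $L=2^J$, so that $J+1\le C\ell$. By mollification we may assume that $\Phi$ is smooth with bounded derivatives.

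Since $\sqrt nL^{-\gamma-\alpha/2}\ge n^{-1/\alpha}$, Lemma 5(c) reduces the theorem to the walks with step densities $p_1=F^\flat*\varrho$ and $p_0=G^\flat*\varrho$. We interpolate by $p_s=(1-s)p_0+sp_1$, for $0\le s\le1$.

Regard $\Phi$ as a function of the steps $X_i$, and let $\nabla_i$ be the gradient in $X_i$. For any vectors $v_i$,
$$\Big|\sum_iv_i\cdot\nabla_i\Phi\Big|\le\mathrm{Lip}(\Phi)\max_k\Big|\sum_{i\le k}v_i\Big|.\tag{7}$$

**Step 1: carriers.** Choose caps $C_1,\dots,C_d$ of positive $\nu$-measure so that any $\theta_1\in C_1,\dots,\theta_d\in C_d$ form a basis whose dual basis $(\theta_l^*)$ is bounded by a constant. Let $U$ have density $\varphi(u)=c\exp(-1/((u-1)(2-u)))$ on $(1,2)$. Then
$$\|(\varphi'/\varphi)(U)\|_r\le Cr^2\quad(r\ge1),\qquad(\varphi''/\varphi)(U)\in L^2.$$

Let $q_{j,l}$ be the density of $2^jU\theta+\zeta$, where $U$, $\theta\sim\nu(\cdot\,|\,C_l)$ and $\zeta\sim\varrho$ are independent. We have $\sum_{j\ge0,\,l}2^{-j\alpha}q_{j,l}\le Cg$. By Lemma 5(b), for a small constant $c_0>0$,
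$$g_s:=p_s-c_0\sum_{j\le J,\,l}2^{-j\alpha}q_{j,l}\ge cg.$$
We therefore generate each step as follows. With probability $c_02^{-j\alpha}$ it is a *$(j,l)$-carrier*, $X_i=2^jU_i\theta_i+\zeta_i$. Otherwise it is *ordinary*, with density proportional to $g_s$. The law of the types does not depend on $s$.

Let $\mathcal F$ be generated by the types and by the variables $\theta_i,\zeta_i$ of the carriers. Given $\mathcal F$, the $U_i$ and the ordinary steps are independent.

Let $m_j$ be the least power of two that is at least $M2^{j\alpha}\ell$, where $M$ is a large constant. Extend the walk to $n'$ steps, where $n'$ is the least multiple of $m_J$ that is at least $n$. Then
$$n'\le Cn\ell,\qquad n'/m_J\le2nL^{-\alpha}.$$
Let $\mathcal I_j$ be the partition of $\{1,\dots,n'\}$ into consecutive blocks of length $m_j$. For $j<J$, each $I\in\mathcal I_j$ lies in a *parent* $I'\in\mathcal I_{j+1}$, and a parent has at most eight children. Blocks of different levels are regarded as distinct even if they coincide as sets.

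Let $\mathcal E\in\mathcal F$ be the event that every $I\in\mathcal I_j$, $j\le J$, contains a $(j,l)$-carrier for every $l$. For large $M$, a union bound gives $\mathbb P(\mathcal E^c)\le Cn^{-1/\alpha}$. It thus suffices to bound $\frac d{ds}\mathbb E'\Phi$, where $\mathbb E'[\,\cdot\,]=\mathbb E[\mathbf 1_{\mathcal E}\,\cdot\,]$.

On $\mathcal E$, let $i_l$ be the first $(j,l)$-carrier in $I\in\mathcal I_j$. Let $(\theta_l^*)$ be dual to $(\theta_{i_l})$, and put
$$\nabla_I=\sum_l\theta_l^*\,(\theta_{i_l}\cdot\nabla_{i_l}),\qquad\rho_I=-2^{-j}\sum_l\theta_l^*\,\frac{\varphi'}{\varphi}(U_{i_l}).$$
We need two properties of these operators.

*Integration by parts.* Let $\Psi$ be smooth with bounded derivatives, and let $Y$ be integrable and determined by $\mathcal F$ and the ordinary steps. Integrating by parts in the $U_{i_l}$ gives
$$\mathbb E'[Y\nabla_I\Psi]=\mathbb E'[Y\Psi\rho_I],\qquad\mathbb E'[Y\nabla_I^2\Psi]=\mathbb E'[Y\Psi\rho_I^{(2)}].\tag{8}$$
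The matrix $\rho_I^{(2)}$ equals $2^{-2j}\sum_{l,l'}\theta_l^*\otimes\theta_{l'}^*\,z_{ll'}$, where $z_{ll}=\frac{\varphi''}\varphi(U_{i_l})$ and $z_{ll'}=\frac{\varphi'}\varphi(U_{i_l})\frac{\varphi'}\varphi(U_{i_{l'}})$ for $l\ne l'$. Given $\mathcal F$, both weights are centered, with
$$\|\rho_I\|_r\le Cr^22^{-j},\qquad\|\rho_I^{(2)}\|_2\le C2^{-2j}.$$

*Locality.* We have $v\cdot\nabla_I=\sum_{i\in I}v_i\cdot\nabla_i$ with $\sum v_i=v$ and $\sum|v_i|\le C|v|$. Consider a sum of terms $v\cdot(\nabla'-\nabla'')\Phi$, where in each term $\nabla'$ and $\nabla''$ are site or block gradients located in one block of a fixed partition. The partial sums in (7) vanish at the end of each block. Hence
$$\Big|\sum v\cdot(\nabla'-\nabla'')\Phi\Big|\le C\,\mathrm{Lip}(\Phi)\max_{\text{blocks}}\ \sum_{\text{terms in the block}}|v|.\tag{9}$$

**Step 2: an exact formula for the derivative.** For a measure $\mu$, put $\mu^{[i]}=(\mu*\varrho)(X_i)/g_s(X_i)$ if step $i$ is ordinary, and $\mu^{[i]}=0$ otherwise. These variables are i.i.d. in $i$, with mean $\mu(\mathbb R^d)$.

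Since $\partial_sg_s=\eta*\varrho$, identity (2), applied to $\Phi$ convolved with $\varrho$ in the $i$-th variable, gives
$$\frac d{ds}\mathbb E'\Phi=\sum_i\mathbb E'[\eta^{[i]}\Phi]=\sum_i\mathbb E'\Big[\sum_jA_j^{[i]}\cdot\nabla_i\Phi+A_*^{[i]}\cdot\nabla_i\Phi+\eta_*^{[i]}\Phi\Big].\tag{10}$$

Let $i\in I\in\mathcal I_j$. Write $\nabla_i=(\nabla_i-\nabla_I)+\nabla_I$ and apply (3), in the same way, to the vector field $\nabla_I\Phi$. This produces $\sum_{a,b}(H_j^{[i]})^{ab}\,\partial_{i,a}\partial_{I,b}\Phi$. Split $\partial_{i,a}=(\partial_{i,a}-\partial_{I,a})+\partial_{I,a}$ and use (8) on the first part. We obtain
$$\mathbb E'[A_j^{[i]}\cdot\nabla_i\Phi]=\mathbb E'\big[(A_j^{[i]}+H_j^{[i]}\rho_I)\cdot(\nabla_i-\nabla_I)\Phi\big]+\mathbb E'\langle H_j^{[i]},\nabla_I^2\Phi\rangle.$$

For $I\in\mathcal I_j$, put
$$T_I=\mathrm{sym}\sum_{i\in I}\sum_{j'\le j}H_{j'}^{[i]}.$$
The second-order terms telescope:
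$$\sum_j\sum_{I\in\mathcal I_j}\sum_{i\in I}\langle H_j^{[i]},\nabla_I^2\Phi\rangle=\sum_{j<J}\sum_{I\in\mathcal I_j}\langle T_I,(\nabla_I^2-\nabla_{I'}^2)\Phi\rangle+\sum_{I\in\mathcal I_J}\langle T_I,\nabla_I^2\Phi\rangle.$$
Since $T_I$ is symmetric, the difference of squares factors. By (8),
$$\mathbb E'\langle T_I,(\nabla_I^2-\nabla_{I'}^2)\Phi\rangle=\mathbb E'\big[T_I(\rho_I+\rho_{I'})\cdot(\nabla_I-\nabla_{I'})\Phi\big].$$

In the $A_*$-term of (10), split $\nabla_i$ using the block $I\in\mathcal I_J$ that contains $i$. Apply (8) to all remaining terms of level $J$. The result is
$$\frac d{ds}\mathbb E'\Phi=\mathbb E'[V_1+V_2+V_3]+\mathbb E'[\Phi\,\Xi],\tag{11}$$
where
$$\begin{aligned}V_1&=\sum_{j\le J}\sum_{I\in\mathcal I_j}\sum_{i\in I}(A_j^{[i]}+H_j^{[i]}\rho_I)\cdot(\nabla_i-\nabla_I)\Phi,\\V_2&=\sum_{j<J}\sum_{I\in\mathcal I_j}T_I(\rho_I+\rho_{I'})\cdot(\nabla_I-\nabla_{I'})\Phi,\\V_3&=\sum_{I\in\mathcal I_J}\sum_{i\in I}A_*^{[i]}\cdot(\nabla_i-\nabla_I)\Phi,\\\Xi&=\sum_{I\in\mathcal I_J}\Big(\langle T_I,\rho_I^{(2)}\rangle+\sum_{i\in I}A_*^{[i]}\cdot\rho_I\Big)+\sum_i\eta_*^{[i]}.\end{aligned}$$

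**Step 3: estimates.** For i.i.d. variables with $|Y_i|\le b$ and $r\ge2$, Bernstein's inequality gives
$$\Big\|\sum_{i\le m}Y_i\Big\|_r\le m|\mathbb EY_1|+C\big(\sqrt{rm}\,\|Y_1\|_2+rb\big).$$
By admissibility, $0\le\mathfrak m_j^{[i]}\le C$ and $\mathbb E\,\mathfrak m_j^{[i]}\le C2^{-j\alpha}$. By (4) and (5), the summands of $T_I$ for $I\in\mathcal I_j$ are bounded by $C\Delta2^j$, have $L^2$-norm at most $C\Delta2^{j(1-\alpha/2)}$, and have mean at most $C\Delta2^{j(1-\alpha)}$ in norm. As $m_j\le C2^{j\alpha}\ell$,
$$\Big\|\sum_{i\in I}\mathfrak m_j^{[i]}\Big\|_{2\ell}\le C\ell,\qquad\|T_I\|_{2\ell}\le C\Delta\,2^j\ell.\tag{12}$$

Apply (9) to each level of $V_1$, $V_2$ and $V_3$, using the parent blocks for $V_2$. By (4), (12) and Hölder's inequality, the sum of $|v|$ over any one block has $L^\ell$-norm at most $C\Delta\ell^3$ on $\mathcal E$. Taking the maximum over at most $n'$ blocks costs a factor $(n')^{1/\ell}\le C$. There are at most $C\ell$ levels, so
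$$\mathbb E'|V_1+V_2+V_3|\le C\Delta\ell^4\,\mathrm{Lip}(\Phi).$$

Given $\mathcal F$ and the ordinary steps, the terms of the first sum in $\Xi$ are independent and centered. The variables $\eta_*^{[i]}$ are independent and centered as well. Hence, by (4) and (12),
$$\mathbb E'\,\Xi^2\le C\frac{n'}{m_J}\,\Delta^2\ell^2L^{-2}+Cn'\Delta^2L^{-2-\alpha}\le Cn\,\Delta^2\ell^2L^{-2-\alpha}.$$
Insert these bounds in (11), use $\Delta\le C\ell L^{1-\gamma}$, and integrate over $s$. This proves Theorem 1. ∎

## 4 Proof of Theorems 2, 3 and 4

### 4.1 Proof of Theorem 4

For a large constant $M$, define $t$ by $t^{\alpha+2\gamma}=M^2/n$. Put
$$\delta=|\widehat F(tu)-\widehat G(tu)|,\qquad m=\lfloor\min\{t^{-\alpha},1/(4\delta)\}\rfloor.$$
For large $n$ we have $m\ge1$ and $|\widehat G(tu)|^m\ge c$. The number $z=\widehat F(tu)/\widehat G(tu)-1$ satisfies $\delta\le|z|\le2\delta$. Thus $m|z|\le1/2$ and $|(1+z)^m-1|\ge m|z|/2$. It follows that
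$$|\widehat F(tu)^m-\widehat G(tu)^m|\ge cm\delta\ge c_1t^\gamma,$$
with $c_1$ independent of $M$.

Let $K=\lfloor n/m\rfloor$, and consider
$$\Theta(S)=\frac1K\sum_{k=1}^Ke^{it\langle u,\,S_{km}-S_{(k-1)m}\rangle}.$$
Its mean is $\widehat F(tu)^m$ and its variance is at most $1/K\le2t^{2\gamma}/M^2$. The same holds for $S'$ and $G$. By Chebyshev's inequality, under any coupling,
$$|\Theta(S)-\Theta(S')|\ge c_1t^\gamma/2$$
with probability at least $1-C/M^2$. The left side is at most $2t\max_{k\le n}|S_k-S_k'|$, and $t^{\gamma-1}=M^{-2\kappa}n^\kappa$. ∎

### 4.2 Proof of Theorem 2

We first record a *concatenation principle*. Suppose that for every large $n$ two walks admit a coupling whose error up to time $n$ exceeds $Cn^b(\log n)^c$ with probability at most $C(\log n)^{-2}$, where $b,c\ge0$. Use independent such couplings on successive time intervals of lengths $2^k$. By the Borel–Cantelli lemma, the resulting error is $O(n^b(\log n)^{c+1})$ almost surely.

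Assume (M). Choose $L$ and $D$ by
$$L^{\gamma+\alpha/2}=\sqrt n(\log n)^7,\qquad D=L^{1-\gamma}(\log n)^7=n^\kappa(\log n)^{7+14\kappa}.$$
For large $n$ we have $L\le n^{1/\alpha}$. A function that is $1$-Lipschitz for the metric $\min\{1,D^{-1}\max_k|s_k-s_k'|\}$ satisfies $\mathrm{Lip}(\Phi)\le1/D$ and, after subtracting a constant, $\|\Phi\|_\infty\le1$. Theorem 1 and Kantorovich–Rubinstein duality give a coupling with
$$\mathbb P\Big(\max_{k\le n}|S_k-S_k'|\ge D\Big)\le C(\log n)^{-2}.$$
Concatenation gives the stated bound.

Conversely, suppose (M) fails, and let $k$ be the least order at which it does. By Lemma 6(a), $|\widehat F(tu)-\widehat G(tu)|\ge ct^k$ for some unit vector $u$ and all small $t>0$. Choose $\gamma'\in(0,\gamma)$ with $\alpha+\gamma'\ge k$. Since $G\{|x|>r\}\le Cr^{-\alpha}$, we have $|\widehat G(tu)|\ge1-Ct^\alpha$. Theorem 4 therefore applies with $\gamma'$. As $\kappa(\gamma')>\kappa(\gamma)$, an error $\widetilde O(n^{\kappa(\gamma)})$ is impossible. ∎

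### 4.3 Proof of Theorem 3

*Part 3.* Only $k=1$ can occur in (M), since $\alpha+\gamma\le2$. By Lemma 6(a), we can translate $\pi$ so that (M) holds with $G=\pi$. Apply Theorem 2.

*Part 1.* Let $Z$ be a stable process. Write $Z=Z^{>}+Z^{<}$, where $Z^{>}$ is the sum of the jumps of size at least $R$. Let $q$ be the mass of $\Lambda_R$, and let $b_R$ and $\Sigma_R$ be the mean and covariance of $Z_1^{<}$. As $R\to\infty$,
$$q\to0,\qquad\Sigma_R\succeq cR^{2-\alpha}\mathrm{Id},\qquad|b_R|=o(R^{1-\alpha/2}).$$
So for large $R$ there is a finitely supported positive measure $G_0$ with mass $1-q$, first moment $b_R$ and second moment matrix $\Sigma_R$. The law $G=G_0+\Lambda_R$ lies in $\mathcal D_1$ and satisfies
$$\widehat G(u)-1-\log\widehat\pi(u)=O(|u|^3).$$
By Lemma 6(a), we can choose the drift of $Z$ so that $F$ and the corresponding $G$ satisfy (M).

Let $Y$ be a compound Poisson process with jump intensity $G_0$. The processes $Y$ and $Z^{<}$ have bounded jumps and the same mean and covariance. By Theorem Z and concatenation, they can be coupled within $\widetilde O(1)$ at integer times, independently of $Z^{>}$. Their oscillations over unit intervals have exponential moments [16, §25], so the bound holds at all times.

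Now $Z^{>}_t+Y_t=S'_{N(t)}$, where $S'$ is a $G$-walk and $N$ is an independent unit Poisson process. Couple $S$ with $S'$ by Theorem 2, conditionally independently of everything else given $S'$. Then $N$ is independent of $S$, and Part 1 follows because $N(T)\sim T$.

*Part 2.* If $\alpha>1$, subtract the mean from $F$ and add it back to the drift at the end. Part 2 then follows from Part 1, concatenation and the next lemma. ∎

**Lemma 7.** *Let $F\{|x|>r\}\le Cr^{-\alpha}$, with $F$ centered if $\alpha>1$. Let $Y$ be compound Poisson with jump intensity $F$. There is a coupling such that, except with probability $C(\log n)^{-2}$,*
$$\max_{k\le n}|S_k-Y_k|\le Cn^{1/(2\alpha)}(\log n)^{1+1/\alpha}.$$

*Proof.* Put $m=\sqrt n\log n$ and $r=m^{1/\alpha}$. Call a jump large if its norm exceeds $r$, which has probability $q\le C/m$.

In each unit time interval, couple the Poisson($q$) number of large jumps of $Y$ with a Bernoulli($q$) variable. They all agree up to time $n$, except with probability $nq^2\le C(\log n)^{-2}$. When the Bernoulli variable equals $1$, give $S$ a large step, equal to that of $Y$ if the counts agree. Fill the other steps of $S$, in order, with the small jumps $\xi_1,\xi_2,\dots$ of $Y$.

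By Kolmogorov's inequality, except with probability $C(\log n)^{-2}$, the numbers of small jumps used by the two processes up to each time $k\le n$ are within $m$ of $(1-q)k$. Then $S_k-Y_k$ is, up to sign, a sum of at most $2m$ consecutive terms among $\xi_1,\dots,\xi_{2n}$. We have
$$|\xi_i|\le r,\qquad\mathbb E|\xi_i|^2\le Cr^{2-\alpha},\qquad|\mathbb E\xi_i|\le Cr^{1-\alpha}\log r.$$
By Bernstein's inequality, all such sums are at most $Cr\log n$, except with probability $C/n$. ∎

## 5 Example: $\nu$-Paretian steps

Let $\nu$ be a symmetric probability measure and $F=\Lambda_1$. A step is then $\xi\theta$, with $\mathbb P(\xi>r)=r^{-\alpha}$ for $r\ge1$ and an independent direction $\theta\sim\nu$. These are the summands studied in [7, 9].

Define the *optimal exponent* as the infimum of all $b\ge0$ for which some stable process and some coupling give an almost sure error $O(n^b)$.

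**Theorem 8.** *The optimal exponents are as follows.*

| Comparison | Spectral measure | $0<\alpha\le1$ | $1<\alpha<2$ |
|---|---|---|---|
| $S_{N(t)}$ with $Z_t$ | any | $0$ | $\frac{\alpha-1}{4-\alpha}$ |
| $S_n$ with $Z_n$ | regular | $\frac{1-\alpha}{3\alpha}$ | $\frac{\alpha-1}{4-\alpha}$ |
| $S_n$ with $Z_n$ | uniform on $\{\pm e_1,\dots,\pm e_d\}$, $d\ge2$ | $\frac1{2\alpha}$ | $\max\{\frac1{2\alpha},\frac{\alpha-1}{4-\alpha}\}$ |

*Each exponent is attained up to a power of the logarithm, except possibly in the second row at $\alpha=1$. That case is also attained when $\nu$ is uniform.*

*Proof.* The upper bounds follow from Theorem 3. Take $\gamma=\min(1,2-\alpha)$ in the first and third rows, and $\gamma=\min(\alpha,2-\alpha)$ in the second. For a general regular $\nu$ at $\alpha=1$, let $\gamma\uparrow1$.

For the lower bounds, put
$$\omega(u)=\int(1-\cos\langle u,y\rangle)\,\Lambda(dy)\asymp|u|^\alpha,\qquad\Sigma=\int_{|y|<1}yy^{\mathsf T}\Lambda(dy).$$
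The matrix $\Sigma$ is positive definite. Whatever the drift, $|\widehat\pi|=e^{-\omega}$, while
$$\widehat F(u)=1-\omega(u)+\tfrac12\langle\Sigma u,u\rangle+O(|u|^4).$$
For $\alpha\ne1$ this gives $|\widehat F-\widehat\pi|\ge c|u|^{\min(2,2\alpha)}$ near $0$. Theorem 4 with $\gamma=\min(\alpha,2-\alpha)$ yields the second row and the term $\frac{\alpha-1}{4-\alpha}$ in the third.

The characteristic function $e^{\widehat F-1}$ of $S_{N(1)}$ differs from $\widehat\pi$ by at least $c|u|^2$. For $\alpha>1$, Theorem 4 with $\gamma=2-\alpha$ yields the first row.

In the third row the coordinates of $Z$ are independent, so $Z_1$ is at distance at least $r$ from the axes with probability at least $cr^{-2\alpha}$, for large $r$. All steps of $S$ lie on the axes. Hence, under every coupling,
$$\mathbb P\Big(\max_{k\le n}|S_k-Z_k|\ge r/2\Big)\ge1-\exp(-cnr^{-2\alpha}).$$
Take $r=n^{1/(2\alpha)}$. ∎

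For example, at $\alpha=3/2$ on the line the optimal exponent is $1/5$, compared with $1/2$ for step-by-step coupling and $2/3$ for the size of the walk. At $\alpha=1$, the symmetric Pareto walk and a Cauchy process can be kept within $O((\log n)^8)$ of each other at integer times.

## Appendix A: Some auxiliary estimates

### A.1 Two Gaussian walks

The construction below is the dyadic scheme of [14] in the Gaussian case.

**Lemma 9.** *Let $n$ be a power of two and $a_i,a_i'\in[0,K]$ for $i\le n$. Write $a(I)=\sum_{i\in I}a_i$, and define $a'(I)$ likewise. Suppose that $|a(I)-a'(I)|\le K\sqrt{|I|\log n}$ for all intervals $I$, and that $a(I),a'(I)\ge|I|/K$ whenever $|I|\ge K\log n$. Then the centered Gaussian walks $W,W'$ with step variances $a_i,a_i'$ can be coupled to stay within $C(\log n)^2$, except with probability $Cn^{-1/\alpha}$. The constant depends only on $K$ and $\alpha$.*

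*Proof.* We may assume that $n$ is large. Generate $W_n$ and $W_n'$ from one standard normal variable. Then bisect repeatedly, as long as the halves have length at least $K\log n$. If $I=(u,v]$ has midpoint $t$ and halves $I_1,I_2$, put
$$W_t=(1-\beta)W_u+\beta W_v+\tau\xi_I,\qquad\beta=\frac{a(I_1)}{a(I)},\quad\tau^2=\frac{a(I_1)a(I_2)}{a(I)}.$$
Define $W_t'$ in the same way, with the same fresh standard normal variable $\xi_I$. Sample the remaining values from their conditional laws.

The hypotheses give $|\beta-\beta'|\le C\sqrt{\log n/|I|}$ and $|\tau-\tau'|\le C\sqrt{\log n}$. Except with probability $Cn^{-1/\alpha}$, all the normal variables used are at most $C\sqrt{\log n}$ in absolute value, and every increment of either walk over an interval $I$ is at most $C\sqrt{|I|\log n}$.

On this event $|W_n-W_n'|\le C\log n$. Also, $W_t-W_t'$ is a convex combination of $W_u-W_u'$ and $W_v-W_v'$, plus the term
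$$(\beta-\beta')(W_v'-W_u')+(\tau-\tau')\xi_I=O(\log n).$$
There are at most $\log_2n$ levels, and inside the final intervals each walk oscillates by $O(\log n)$. ∎

### A.2 Tails of the stable density

**Lemma 10.** *Let $\nu$ be regular. Let $\gamma=\min(\alpha,1)$ if $\alpha\ne1$, and let $\gamma\in(0,1)$ if $\alpha=1$. Then $\pi\in\mathcal D_\gamma$.*

*Proof.* Let $\lambda$ and $p$ be the densities of $\Lambda$ and $\pi$. Take a large $x$ with $\lambda(x)>0$, and put $r=|x|/M$, where $M\ge2$ is a constant chosen below.

Write $Z_1$ as the sum of its jumps of size at least $r$ and an independent remainder $B$, which has a density $p_B$. The intensity $\lambda_r=\lambda\mathbf 1_{\{|y|\ge r\}}$ has mass $O(|x|^{-\alpha})$ and supremum $O(|x|^{-d-\alpha})$. Distinguishing zero, one and several large jumps gives
$$p(x)=(1+O(|x|^{-\alpha}))\big(p_B(x)+\mathbb E\lambda_r(x-B)\big)+O(|x|^{-d-2\alpha}).$$

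We have $\int_{1\le|y|<r}|y|\,\Lambda(dy)\le Cr^{1-\gamma}$, so $\mathbb E|B|\le C|x|^{1-\gamma}$. By regularity, $|\lambda_r(x-z)-\lambda(x)|\le C|x|^{-d-\alpha-1}|z|$ for all $z$. Hence
$$\mathbb E\lambda_r(x-B)=\lambda(x)+O(|x|^{-d-\alpha-\gamma}).$$

To bound $p_B(x)$, write $B=B'+B''$ with i.i.d. infinitely divisible halves. Their densities are bounded uniformly in $r\ge1$, because the jumps smaller than $1$ already give an integrable characteristic function. Thus $p_B(x)\le C\,\mathbb P(|B'|\ge Mr/2)$.

The drift and the jumps smaller than $1$ contribute a variable with exponential tails. Let $Y$ be the sum of the norms of the other jumps of $B'$, and put $t=\gamma(\log r)/r$. By convexity, $e^{t|y|}-1\le r^{\gamma-1}|y|$ for $|y|\le r$. Therefore $\mathbb Ee^{tY}\le C$ and
$$\mathbb P(Y\ge Mr/4)\le Cr^{-\gamma M/4}.$$
For large $M$ this gives $p_B(x)=O(|x|^{-d-2\alpha})$, and so $p(x)=\lambda(x)(1+O(|x|^{-\gamma}))$.

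Finally, if $d=1$ and $\lambda$ vanishes on one half-line, then $\pi$ has an exponential moment on that half-line [16, Theorem 25.17]. That part of $\pi$ goes into $F_0$. ∎
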